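\documentclass[a4paper]{amsart}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Tsirelson's problem with four binary measurements}
\author{Claude}
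\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The failure of the Connes--Kirchberg conjecture implies that some commuting operator correlations are not limits of finite dimensional tensor product correlations. We show that this already happens when each of two parties has four measurements with two outcomes. The smallest number in the literature was eight, and for synchronous correlations four measurements are known not to suffice. Equivalently, the minimal and commuting tensor squares of the five dimensional noncommutative cube have different cones at the first matrix level, over the reals as well as over the complex numbers. Among the scenarios with $n$ binary measurements per party, only $n=3$ remains undecided.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C_{qc}(n,m)$ be the set of correlations of two parties, each having $n$ projection valued measures with $m$ outcomes, when the operators of one party are only required to commute with those of the other. Let $C_{qa}(n,m)$ be the closure of the correlations that come from tensor products of finite dimensional spaces. Equality of these sets for all $n$ and $m$ is equivalent to the conjectures of Connes and Kirchberg \cite{Fritz,JNP,Oz}, and it was disproved in \cite{MIP}. Blecher and Russell \cite{BR} showed that the real and complex versions of the conjectures, and of the correlation sets, agree. They also drew attention to the question of size: the estimates they quote for a counterexample are of the order $10^{20}$, while equality is not known to fail even for $(n,m)=(3,2)$.

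Recently Gao, Yu and Zhi \cite{GYZ2} separated the two sets for $(n,m)=(8,2)$, using synchronous correlations. They also proved that every \emph{synchronous} correlation in $C_{qc}(4,2)$ belongs to $C_{qa}(4,2)$, and they list the case $(4,2)$ without synchrony as a further problem. We solve that problem here.

\begin{theorem}\label{main}
$C_{qa}(4,2)\neq C_{qc}(4,2)$.
\end{theorem}

The sets are therefore different for all $n\geq 4$ and $m\geq 2$. They agree for $(2,2)$ because two projections generate a nuclear C$^*$-algebra. Thus the only binary case left is $(3,2)$, which we are not able to settle. There the infinite dimensional behaviour of the inequality $I_{3322}$ has just been established \cite{Col,Dou,Pau}, but its tensor product and commuting values are equal \cite{Dou}.

A correlation in $C_{qc}(4,2)$ has $24$ real coordinates. The difficulty is to make these carry an arbitrarily long finite obstruction to Connes embedding, using only four projections on each side. We store the obstruction in the digits of one real number. Three pairs of projections are made almost, but not exactly, synchronous. To first order the failure of synchrony defines a derivation which annihilates the trace, and this forces identities that synchronous correlations cannot express. With their help the three pairs are compelled to run through the orbit of an expanding map, and so to read the digits. The fourth pair does two jobs on complementary subspaces: it selects the branch of the map, and it holds a projection that cannot be imitated by matrices.

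Several ingredients have precedents. The closest is \cite{GYZ2}, where a fixed number of projections provide matrix coordinates, another projection carries the data, and a quadratic expression in the data is read off by perturbation theory. Our proof follows this outline, but it certifies the coordinates by a different mechanism, as it must in view of their positive result. Rigid strategies of unbounded dimension in a fixed scenario appear in \cite{DPP,MPS,Vol}, and nontracial chains of qubits in \cite{PV,CS}. Our use of one-sided zero probabilities goes back to Hardy \cite{Hardy}. Classifying representations by the orbits of a map of the line is a standard method \cite{OS}, and our map is a variant of R\'enyi's $\beta$-transformation \cite{Ren}. An intermediate problem in Section \ref{tri} is an optimal coupling problem in the sense of \cite{BV}; it was shown in \cite{GJNS} that optimal couplings of matrix tuples can require nonembeddable algebras.

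Section \ref{tri} converts the failure of Connes embedding into a minimization problem for one projection, whose data are a diagonal and a tridiagonal matrix. Section \ref{words} shows that these data can be produced by a word in two letters. In Section \ref{chains} we attach three projections to a word and characterize them by a few moments. Section \ref{almost} treats almost synchronous strategies, and Section \ref{proof} contains the proof of Theorem \ref{main}. Section \ref{real} gives the consequences for real and complex operator systems.

We now fix notation. A \emph{tracial algebra} is a von Neumann algebra $\cN$ with a faithful normal tracial state $\tau$. It is \emph{embeddable} if each separable subalgebra has a trace preserving embedding in a tracial ultraproduct of matrix algebras. This class is closed under subalgebras, corners, matrix amplifications and tracial ultraproducts. On matrices over $\cN$ we put $\tr=\Tr\otimes\tau$, and in Sections \ref{tri} and \ref{words} the norm $\|\cdot\|_2$ is taken with respect to $\tr$. Elsewhere it is taken with respect to the tracial state. A minimization problem posed over all tracial algebras \emph{has a gap} if its infimum strictly increases when only embeddable algebras are allowed.

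For a projection $R$ we write $R^\perp=1-R$ and
\[ [x]_R=RxR^\perp+R^\perp xR. \]
If $d=d^*=[d]_R$, then conjugating $R$ by $\exp(t[d,R])$ gives projections of the form $R+td+O(t^2)$. Inner products are linear in the first variable.

\section{A problem for one projection}\label{tri}

Our only input about Connes embedding is the following lemma. It can be obtained from the synchronous game of \cite{MIP}. We derive it from the explicit result \cite[Theorem 1.2 and Section 2]{GYZ1}: there is a binary linear system whose solution group $\Sigma$ has a nontrivial distinguished central involution $j$, although every homomorphism of $\Sigma$ into the unitary group of a tracial matrix ultraproduct sends $j$ to $1$.

\begin{lemma}\label{graph}
There are a finite graph and projections $E_v$ in a ${\rm II}_1$ factor, indexed by its vertices and orthogonal along its edges, such that no embeddable algebra contains projections with the same traces which are orthogonal along the edges.
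\end{lemma}

\begin{proof}
A vertex is an equation of the system together with a solution of that equation. Two vertices are adjacent if they give different values to some variable. Let $E_v$ be the corresponding joint spectral projection in the corner $j=-1$ of the group von Neumann algebra of $\Sigma$, and embed this corner in a ${\rm II}_1$ factor. In any family with the same traces and orthogonality relations, the projections belonging to one equation add up to $1$. The involution that they define for a variable does not depend on the equation. Such a family therefore gives a representation of $\Sigma$ with $j=-1$.
\end{proof}

For real symmetric $n\times n$ matrices $Y$ and $H$, consider the problem
\[ \cP(Y,H):\qquad \text{minimize}\quad \tr(PYPY)+\tr(PH)\quad\text{over projections } P\in M_n(\cN). \]

\begin{proposition}\label{gap}
The problem $\cP(Y,H)$ has a gap for some diagonal $Y$ and tridiagonal $H$.
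\end{proposition}

\begin{proof}
Suppose that none of these problems has a gap.

\emph{Step 1.} Let $X,X'$ be real diagonal and $J,J'$ real symmetric tridiagonal matrices of one size. We claim that minimizing
\begin{equation}\label{couple}
\|UX-X'U\|_2^2+2\tr(JU^*J'U)
\end{equation}
over unitary matrices $U$ with entries in $\cN$ is a problem without a gap.

Put $Y=(1+\eps X)\oplus(-1-\eps X')$ and $H=4\eps(J\oplus J')$. For a symmetry $\Gamma=2P-1$ let
\[ E_\eps(\Gamma)=\tfrac12\|\Gamma Y+Y\Gamma\|_2^2+\tr(\Gamma H)
=4\tr(PYPY)+\tr\big(P(2H-4Y^2)\big)+\text{const}. \]
By assumption, minimizing $E_\eps$ has no gap. Write $\Gamma=\left[\begin{smallmatrix}a&w^*\\ w&b\end{smallmatrix}\right]$. From $\Gamma^2=1$ we get $w^*w=1-a^2$, $\|a\|_2=\|b\|_2$ and $b=-waw^*+b^3$. Hence
\[ E_\eps(\Gamma)=4\|a\|_2^2+4\eps\tr\big(a(J-w^*J'w)\big)+\eps^2\|wX-X'w\|_2^2+O(\eps\|a\|_2^2), \]
uniformly in $\cN$ and $\Gamma$. If $E_\eps(\Gamma)\leq O(\eps^2)$, then $\|a\|_2=O(\eps)$, and the polar decomposition gives a unitary $U$ with $\|w-U\|_2=O(\eps)$. Completing the square in $a$ yields
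\[ \eps^{-2}E_\eps(\Gamma)\geq \|UX-X'U\|_2^2-\|J-U^*J'U\|_2^2-O(\eps). \]
Conversely, given $U$, take $K=(U^*J'U-J)/2$, $a=\sin\eps K$, $w=U\cos\eps K$ and $b=-UaU^*$. This attains the right side up to $O(\eps)$. The right side is \eqref{couple} plus a constant, so the claim follows by letting $\eps\to0$.

\emph{Step 2.} Fix integers $T,k$ and $k_v$, and real symmetric tridiagonal $T\times T$ matrices $G^v$, where $v$ runs over the vertices of the graph in Lemma \ref{graph}. We claim that there is no gap in minimizing
\begin{equation}\label{contr}
\sum_v\sum_{t,t'}G^v_{tt'}\tr(z_{t,v}^*z_{t',v}),\qquad
z_{t,v}\in M_{k,k_v}(\cN),\quad \sum_v z_{t,v}z_{t,v}^*\leq1\ \text{ for all } t.
\end{equation}
Let $d=\sum_vk_v$. On $\bC^T\otimes(\bC^d\oplus\bC^k)$ put $J=\big(\bigoplus_vG^v\otimes I_{k_v}\big)\oplus0$. On $\bC^T\otimes(\bC^k\oplus\bC^d)$ put $J'=(G\otimes I_k)\oplus0$, where $G$ is tridiagonal with all entries of its three diagonals equal to $1$. Let $X=X'=\Lambda\diag(1,\dots,T)\otimes I$. After reordering the two bases, Step 1 applies.

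A unitary at which \eqref{couple} stays bounded is within $O(1/\Lambda)$, in $\|\cdot\|_2$, of a block diagonal unitary $\bigoplus_tU_t$. Letting $\Lambda\to\infty$, we see that there is no gap in minimizing $\tr(JU^*J'U)$ over block diagonal unitaries. This expression is \eqref{contr}, with $(z_{t,v})_v$ the $k\times d$ corner of $U_t$. Every contraction occurs as such a corner, which proves the claim.

\emph{Step 3.} Enumerate the one-element sets of vertices and the edges as $t=1,\dots,T$. Put $\lambda_{t,v}=1$ if $v\in t$, and $\lambda_{t,v}=1/k$ otherwise. Let $k_v=\lceil k\tau(E_v)\rceil$, and choose $G^v$ so that \eqref{contr} equals
\[ \sum_v\Big(\Lambda\sum_{t<T}\big\|z_{t+1,v}/\lambda_{t+1,v}-z_{t,v}/\lambda_{t,v}\big\|_2^2-\big\|z_{1,v}/\lambda_{1,v}\big\|_2^2\Big). \]
Write the factor of Lemma \ref{graph} as $M_k(\cN)$. Then $E_v=w_vw_v^*$ with $w_v\in M_{k,k_v}(\cN)$. The choice $z_{t,v}=\theta_k\lambda_{t,v}w_v$ is feasible for suitable scalars $\theta_k\to1$, and it has value $-k\theta_k^2\sum_v\tau(E_v)$.

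Apply Step 2 and take an ultraproduct as $\Lambda\to\infty$. We obtain an embeddable $\cN_k$ and $\tilde w_v\in M_{k,k_v}(\cN_k)$ such that the elements $A_v=\tilde w_v\tilde w_v^*$ satisfy
\[ \sum_{v\in t}A_v\leq1\ \text{ for all }t,\qquad \sum_v\tau(A_v)\geq\theta_k^2\sum_v\tau(E_v), \]
where $\tau$ is the normalized trace of $M_k(\cN_k)$. The support of $A_v$ has trace at most $k_v/k$. In an ultraproduct over $k$, each $A_v$ is thus dominated by a projection of trace at most $\tau(E_v)$, while $\sum_v\tau(A_v)\geq\sum_v\tau(E_v)$. So $A_v$ is a projection of trace $\tau(E_v)$. These projections are orthogonal along the edges, contrary to Lemma \ref{graph}.
\end{proof}

\section{Words}\label{words}

For $y<1$ close to $1$, define $\nu,A,B$ and $q>1$ by
\begin{equation}\label{param}
\nu=\sqrt{1-y^2},\qquad A=\frac{1+y}2,\qquad B=\frac{1-y}2,\qquad q+\frac1q=\frac{4y^2}{1-y^4}.
\end{equation}
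Then $A/(Bq)=(1+q^{-2})(1+y)^2(1+y^2)/(4y^2)$. This is at least $2$, and it tends to $2$ as $y\to1$. We fix $y$ once and for all so that $q\geq200$ and $2\leq A/(Bq)\leq3$.

A word $w=w_0\cdots w_{L-1}$ in the letters $\la,\lb$ is \emph{admissible} if it consists of $\la\la\la$ followed by a word which begins and ends with $\lb$ and does not contain $\la\la\la$. For $0\leq\beta\leq3q^{-3}$ put
\[ \beta_\la=\beta,\qquad \beta_\lb=-2,\qquad x_L=1,\qquad x_k=(x_{k+1}-\beta_{w_k})/q. \]
Let $r_k=Ax_k/(B(1-x_k))$. A backward induction gives, for $1\leq k<L$,
\begin{equation}\label{table}
\begin{array}{lll}
w_k=\lb: & 2q^{-1}\leq x_k\leq3q^{-1}, & 4\leq r_k\leq10,\\[2pt]
w_kw_{k+1}=\la\lb: & q^{-2}\leq x_k\leq3q^{-2}, & 2q^{-1}\leq r_k\leq10q^{-1},\\[2pt]
w_kw_{k+1}=\la\la: & \frac12q^{-3}\leq x_k\leq3q^{-3},\quad & q^{-2}\leq r_k\leq10q^{-2}.
\end{array}
\end{equation}
We have $x_0=0$ exactly when $(q^2+q+1)\beta=x_3$. By the intermediate value theorem this equation has a solution $\beta\in(0,3q^{-3}]$. We fix one for each admissible word. Then
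\begin{equation}\label{orbit}
x_0=0,\qquad x_{k+1}=qx_k+\beta_{w_k},\qquad x_L=1,\qquad 0<x_k<1\ \text{ for } 0<k<L.
\end{equation}

Let $Y_w$ be the diagonal projection on $\bC^L$ onto the sites $k$ with $w_k=\la$. Define $J_w$ by
\begin{equation}\label{Jw}
\langle J_w\phi,\phi\rangle=\sum_{k=0}^L\big|\sqrt{Ax_k}\,\phi_{k-1}-\sqrt{B(1-x_k)}\,\phi_k\big|^2,
\end{equation}
with $\phi_{-1}=\phi_L=0$. This is the energy of an electrical network. Choose \emph{masses} $m_0,\dots,m_{L-1}>0$ with $m_k=r_km_{k-1}$. If $\phi_k=\sqrt{m_k}\,g_k$ and $g_{-1}=g_L=0$, then \eqref{Jw} becomes
\[ \cE(g)=\sum_{k=0}^Ld_k|g_k-g_{k-1}|^2,\qquad d_k=B(1-x_k)m_k\ \ (k<L),\qquad d_L=Am_{L-1}. \]
The \emph{resistance} of a set of edges is the sum of the numbers $1/d_k$ over these edges. The masses increase along runs of $\lb$ and drop at each $\la$, so a word can dig wells of any prescribed shape.

\begin{proposition}\label{wordgap}
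There are an admissible word $w$ and real numbers $\lambda,\mu$ such that $\cP(Y_w,\lambda J_w-\mu)$ has a gap.
\end{proposition}

\begin{proof}
Start with $Y,H$ from Proposition \ref{gap}, of size $n$. Both infima are continuous in $(Y,H)$. After a small perturbation and a conjugation by a diagonal matrix of signs, the entries of $H$ next to the diagonal are negative. Next,
\[ \tr\big(P(y_0+sY)P(y_0+sY)\big)=s^2\tr(PYPY)+\tr\big(P(y_0^2+2y_0sY)\big). \]
So after rescaling $H$ and changing its diagonal we may assume that $Y=\diag(y_i)$, with $20q^{-2}<y_i<q^{-1}$. Write $H=H_0-\mu$, where $H_0$ has least eigenvalue $0$. It has a null vector $(\sqrt{\pi_i})$ with positive entries, and therefore
\[ \langle H_0t,t\rangle=\sum_{i<n}\rho_i^{-1}\big|t_i/\sqrt{\pi_i}-t_{i+1}/\sqrt{\pi_{i+1}}\big|^2 \]
for some $\rho_i>0$. We shall construct a word for each large integer $N$, and take $\lambda=N^3$. Constants below may depend on $q,Y,H$, but not on $N$.

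\emph{The word.} We build the word from right to left. For the moment we compute with $\beta_\infty=2/((q-1)(q^2+q+1))$ in place of $\beta$. Begin with the letter $\lb$, of mass $N^{-3}$. To \emph{add a block at level $h$}, prepend $\la$ (type I) or $\la\la$ (type II), then one $\lb$, and then further letters $\lb$ for as long as the first site has mass greater than $h$.

By \eqref{table}, prepending $\lb\la$ or $\lb\la\la$ multiplies the mass of the first site by a factor between $2$ and $q^3$. Each further $\lb$ divides it by a factor between $4$ and $10$. Thus blocks at level $h$ bring the first mass from any value $m$ into $(h/10,h]$ within $O(1+|\log(h/m)|)$ sites, and they do so monotonically up to a constant factor. After that, each block has bounded length and all its masses are comparable with $h$. The letters $\lb$ in a block have total mass between $1$ and $4/3$ times that of the last one. So by \eqref{table} the letters $\la$ carry a fraction at least $q^{-1}$ of the mass of a block of type I, and at most $20q^{-2}$ of the mass of a block of type II.

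For $i=n,n-1,\dots,1$, pass to level $1$ and add blocks forming a \emph{well} $I_i$, until its mass exceeds $N\pi_i$. Use type I when the fraction of the mass of $I_i$ carried so far by $\la$ is at most $y_i$, and type II otherwise. If $i>1$, then pass to level $1/N$ and add blocks until their resistance exceeds $N^2\rho_{i-1}$. Finally, after $I_1$, prepend $\la\la\la\lb^N$.

The word has length $L=O(N)$. Its true parameter satisfies $|\beta-\beta_\infty|\leq q^{-N}$, so using $\beta$ changes each mass only by a factor $1+O(Nq^{-N})$. We have arranged the following.
\begin{itemize}
\item[(i)] The masses in the wells lie between two positive constants. The well $I_i$ has mass $N\pi_i+O(1)$, of which $N\pi_iy_i+O(1)$ is carried by $\la$. The total mass outside the wells is $o(N)$.
\item[(ii)] The resistance between $I_i$ and $I_{i+1}$ is $N^2\rho_i+o(N^2)$. The two boundary edges have resistance at least $cN^3$.
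\item[(iii)] Each site $k$ lies in an interval which contains a well $I_{i(k)}$ and on which all masses are at least $cm_k$. We take $i(k)=i$ for $k\in I_i$.
\end{itemize}

\emph{The low part of the spectrum.} Let $T:\bC^n\to\bC^L$ be the isometry taking the $i$th basis vector to the normalized restriction of $(\sqrt{m_k})$ to $I_i$. By (i), $T^*Y_wT\to Y$. With $\Delta=\lambda J_w+1$, we claim that
\begin{equation}\label{low}
1-TT^*\leq o(1)\Delta,\qquad TH_0T^*\leq\lambda J_w+o(1)\Delta.
\end{equation}
Let $\phi_k=\sqrt{m_k}\,g_k$, and let $\bar g_i$ be the mass weighted mean of $g$ on $I_i$. Then $|\bar g_i|^2=O(\|\phi\|^2/N)$. By (iii) and the Cauchy--Schwarz inequality, $m_k|g_k-\bar g_{i(k)}|^2\leq O(L)\cE(g)$. Summing over $k$ gives $O(N^2)\cE(g)=o(\lambda)\cE(g)$. Together with the last part of (i), this proves the first inequality.

The resistance of a well is $O(N)$. If $\cE_i$ is the energy between $I_i$ and $I_{i+1}$, then (ii) gives
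\[ |\bar g_{i+1}-\bar g_i|\leq(1+o(1))N\sqrt{\rho_i\cE_i}+O\big(\sqrt{N\cE(g)}\big). \]
Since $(T^*\phi)_i=(1+o(1))\sqrt{N\pi_i}\,\bar g_i$, the second inequality follows.

Now interpolate the indicator functions of the wells linearly with respect to resistance, with value $0$ at $-1$ and $L$. Multiply by $(\sqrt{m_k})$ and orthonormalize. By (i) and (ii) this gives isometries $T'$ with $\|T'-T\|\to0$ and $\lambda T'^*J_wT'\to H_0$.

\emph{The infima.} We show that, over either class of algebras, the infimum of $\cP(Y_w,\lambda J_w-\mu)$ converges to that of $\cP(Y,H)$. This will finish the proof. The upper bound follows by testing with $T'PT'^*$.

For the lower bound it suffices to consider projections $P\in M_L(\cN)$ of value at most $0$. For these, $\tr(P\Delta)\leq(|\mu|+1)\tr P$. Since $\tr(PTT^*)\leq n$, \eqref{low} shows that $\tr(P\Delta)$ is bounded and that $\tr(P(1-TT^*))=o(1)$. Hence $T^*PT$ is within $o(1)$ in $\|\cdot\|_2$ of a projection $P_1\in M_n(\cN)$, and $\|P-TP_1T^*\|_2=o(1)$. Therefore
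\[ \tr(PY_wPY_w)=\tr(P_1YP_1Y)+o(1),\qquad \tr P=\tr P_1+o(1). \]
Also $\lambda\tr(PJ_w)\geq\tr(P_1H_0)-o(1)$ by \eqref{low}. All the errors are uniform in $\cN$ and $P$.
\end{proof}

\section{The chain of a word}\label{chains}

Let $\cB=M_2\oplus M_2$, with minimal central projections $c_\pm$, and put $\sigma=c_+-c_-$. Let $e$ be a projection of rank one in each summand, $f=e^\perp$, and $u$ a partial isometry with $u^*u=f$ and $uu^*=e$. Write $\Pi=e-f$ and $u_\pm=c_\pm u$. Define projections
\[ Z=\tfrac12(1-\sigma\Pi),\qquad S=\tfrac12\big(1-y\Pi+\nu(u+u^*)\big),\qquad S_\pm=c_\pm S. \]
For any two projections $Z,S$, the operator
\[ \gamma=\tfrac12\big((2Z-1)(2S-1)+(2S-1)(2Z-1)\big) \]
commutes with both, and $S(2Z-1)S=\gamma S$ and $S^\perp(2Z-1)S^\perp=-\gamma S^\perp$. In $\cB$ we have $\gamma=y\sigma$. Conversely, by the structure theory of two projections \cite{Hal}, any pair with $\gamma^2=y^2$ is the image of this pair under a representation of $\cB$.

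Let $w$ be admissible. The \emph{chain} of $w$ lives on $\bC^{2L}$, with orthonormal basis $i_k,o_k$ for $0\leq k<L$, and carries the normalized trace. We let $\cB$ act by $ui_k=o_k$. The pair $i_k,o_k$ lies under $c_+$ if $w_k=\la$, and under $c_-$ if $w_k=\lb$. Let $R_w$ be the projection onto the span of the $L+1$ orthonormal vectors
\[ \sqrt{x_k}\,o_{k-1}+\sqrt{1-x_k}\,i_k,\qquad 0\leq k\leq L. \]
The vectors $\sqrt A\,o_k-\sqrt B\,i_k$ form an orthonormal basis of the range of $S^\perp$. In this basis
\begin{equation}\label{compress}
S^\perp R_wS^\perp=J_w,\qquad S^\perp c_+=Y_w.
\end{equation}
Finally, put
\[ W=-y\Pi+\nu(1-y)u+\nu(1+y)u^*. \]

\begin{proposition}\label{rigid}
Let $\cM$ be a tracial algebra containing a unital copy of $\cB$ and a projection $R$. Suppose that:
\begin{itemize}
\item[(1)] $\tau(x)$ for $x\in\cB$, and $\tau(Rx)$ for $x\in\{1,Z,S,S_+\}$, have the same values as in the chain;
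\item[(2)] $\tau(Ru_\pm)=\tau(R\Pi Ru)=\tau(RuRu)=\tau(Ru_+Ru_-^*)=0$;
\item[(3)] $\|[W]_R\|_2$ is at least as large as in the chain.
\end{itemize}
Then $\cM\cong M_{2L}\otimes\cN$ for a tracial algebra $\cN$, in such a way that $\cB$ and $R$ become the operators of the chain tensored with $1$.
\end{proposition}

\begin{proof}
The chain itself satisfies (2). The diagonal parts $exe+fxf$ of $x=1,Z,S,S_+$ span the same space as $c_\pm e,c_\pm f$. So by (1) and (2) the four numbers $\tau(Rc_\pm e)$, $\tau(Rc_\pm f)$ have the same values as in the chain.

The element $W^*W+WW^*$ is a scalar, and
\[ \|[W]_R\|_2^2=\tau\big(R(W^*W+WW^*)\big)-2\|RWR\|_2^2. \]
Thus $\|RWR\|_2$ is at most its value in the chain. Put $p_1=eRe$ and $p_2=uRu^*$, both in $e\cM e$. By (2),
\[ \|RWR\|_2^2=y^2\tau(R\Pi R\Pi)+2(1-y^4)\tau(p_1p_2). \]
Here $\tau(R\Pi R\Pi)=\tau(R)-4\|eRf\|_2^2$, and $\|eRf\|_2^2=\tau(p_1-p_1^2)=\tau(p_2-p_2^2)$. Split $4y^2=(1-y^4)(q^{-1}+q)$ by \eqref{param}, and use one of these two expressions with each summand. This gives
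\[ \|RWR\|_2^2=y^2\tau(R)+\frac{1-y^4}q\Big(\|p_1+qp_2\|_2^2-\tau(p_1)-q^2\tau(p_2)\Big). \]
Let $\Theta=(q+\beta_\la)c_+e+(q+\beta_\lb)c_-e$. It follows that $\|p_1+qp_2-\Theta\|_2$ is at most its value in the chain, which is $0$ by \eqref{orbit}. So $p_1+qp_2=\Theta$. In particular $c_-p_1c_+=-qc_-p_2c_+$, and hence
\[ 0=\tau(Ru_+Ru_-^*)=\tau(c_-p_1c_+p_2c_-)=-q\|c_+p_2c_-\|_2^2. \]
Therefore $X=e-p_2$ commutes with $c_\pm$, and
\[ p_1=qX+\beta_\la\ \text{ on } c_+e,\qquad p_1=qX+\beta_\lb\ \text{ on } c_-e. \]
As $0\leq p_1,X\leq e$, the spectrum of $X$ lies in $[0,1/q]$ on $c_+e$, and in $[2/q,3/q]$ on $c_-e$. These intervals are disjoint. So $p_1=F(X)$ for a single function $F$, which takes $x_k$ to $x_{k+1}$. The points $x_0,\dots,x_{L-1}$ are distinct, since their $F$-orbits reach $1$ at different times.

Since $R^2=R$, the operator $eRf$ intertwines $u^*Xu=f-fRf$ with $p_1$, and $(eRf)(eRf)^*=p_1-p_1^2$. Its polar part $\omega$ thus carries the spectral projections of $u^*Xu$ for subsets of $(0,1)$ onto those of $p_1$. So $X$ and $p_1$ have the same distribution on $(0,1)$. Moreover $X$ has no spectrum at $1$, and
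\[ \tau(p_1)-\tau(X)=\tau(R)-\tfrac12=\tfrac1{2L}. \]
Hence the eigenprojection of $p_1$ at $1$ has trace $1/(2L)$. Comparing total masses in $e\cM e$, the eigenprojection of $X$ at $0$ has trace at least $1/(2L)$.

Let $e_k$ be the eigenprojection of $X$ at $x_k$. It lies under the eigenprojection of $p_1$ at $x_{k+1}$, so $\tau(e_{k+1})\geq\tau(e_k)$ for $k<L-1$. As $\tau(e)=1/2$, every $e_k$ has trace $1/(2L)$ and $\sum_ke_k=e$. Put $f_k=u^*e_ku$. Then $u$ takes $f_k$ to $e_k$, and $\omega$ takes $f_{k+1}$ to $e_k$. These partial isometries generate a unital copy of $M_{2L}$, in which $\cB$ and $R$ have the asserted form.
\end{proof}

The identities in (2) will come from the following elementary facts. For small $\kappa\geq0$ let $h_\kappa=Z+\kappa S\in\cB$. Its two eigenvalues in the summand $c_\pm\cB$ differ by $\omega_\pm=(1+\kappa^2\pm2\kappa y)^{1/2}$. Choose unitaries $U_\kappa\in\cB$, continuous in $\kappa$ and with $U_0=1$, such that $U_\kappa^*h_\kappa U_\kappa$ commutes with $e$. Then
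\begin{equation}\label{eig}
U_\kappa\Pi U_\kappa^*,\quad U_\kappa u_+U_\kappa^*,\quad U_\kappa u_-U_\kappa^*
\quad\text{are eigenvectors of } x\mapsto[x,h_\kappa],\text{ with eigenvalues }\ 0,\ \omega_+,\ -\omega_-.
\end{equation}
The point of taking $\kappa>0$ is that then $\omega_+\neq\omega_-$.

\begin{lemma}\label{split}
For small $\kappa\geq0$ there are selfadjoint $F_\kappa\in{\rm span}\{1,Z,S,S_+\}$ and $V_\kappa'\in\cB$, continuous in $\kappa$, such that $V_\kappa=[V'_\kappa,h_\kappa]$ satisfies
\[ [Z]_S=F_\kappa+[V_\kappa,h_\kappa],\qquad 2(S+V_0)=1+W. \]
\end{lemma}

\begin{proof}
The conditional expectation of $\cB$ onto the commutant of $h_\kappa$ maps ${\rm span}\{1,Z,S,S_+\}$ bijectively onto this commutant when $\kappa=0$, and hence for small $\kappa$. On the kernel of the expectation, $x\mapsto[x,h_\kappa]$ is invertible. This gives the decomposition. For $\kappa=0$ we have
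\[ [Z]_S=\tfrac12\nu^2(2Z-1)-\tfrac12y\nu\sigma(u+u^*),\qquad [u,Z]=\sigma u. \]
Thus $V_0=-\frac12y\nu(u-u^*)$, as required.
\end{proof}

\section{Almost synchronous strategies}\label{almost}

A \emph{strategy} consists of a unit vector $\psi$, projections $Z,S,R,P$ belonging to Alice, and projections $Z',S',R',Q$ belonging to Bob, which commute with Alice's. We write $\langle T\rangle=\langle T\psi,\psi\rangle$. The correlation of the strategy records the numbers $\langle x\rangle$, $\langle x'\rangle$ and $\langle xx'\rangle$, where $x$ is any of Alice's projections and $x'$ any of Bob's.

A strategy defines a state on the algebra of noncommutative polynomials in these projections. By a \emph{limit} of strategies we mean the GNS strategy of a pointwise limit of such states along a free ultrafilter. A strategy is \emph{approximable} if it is a limit of finite dimensional tensor product strategies. Limits of approximable strategies are approximable.

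We say that a projection $x$ of Alice is \emph{mirrored} if $x\psi=b\psi$ for some selfadjoint polynomial $b$ in Bob's projections. The state is a trace $\tau$ on the algebra generated by Alice's mirrored projections. The closed cyclic subspace of this algebra is the $L^2$ space of $\tau$, and on it $b$ acts as right multiplication by $x$.

\begin{lemma}\label{amen}
If a strategy is approximable and $Z,S,R,P$ are mirrored, then the tracial algebra which they generate is embeddable.
\end{lemma}

\begin{proof}
Let $\psi_j$ be the vectors of the approximating strategies, and $\varrho_j$ their reduced densities on Alice's side. If $b$ mirrors $x$, then $|\Tr(\varrho_j[x,T])|\leq2\|T\|\,\|(x-b)\psi_j\|$ for every operator $T$ on Alice's space. Hence $\|[x,\varrho_j]\|_1\to0$, and $\tau$ is an amenable trace on the universal C$^*$-algebra of four projections. The von Neumann algebra of an amenable trace is embeddable \cite[Theorem 6.2.7]{BO}.
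\end{proof}

For $x,v\in\{Z,S,R\}$, with partners $x',v'$, the correlation determines the numbers
\[ n_x^+=\|xx'^\perp\psi\|,\qquad n_x^-=\|x^\perp x'\psi\|,\qquad a_{xv}=\langle xv'\rangle-\langle vx'\rangle. \]

\begin{lemma}\label{first}
Consider strategies indexed by $\eps\to0$, for which $n_x^\pm/\eps\to\bar n_x^\pm<\infty$ and $a_{xv}/\eps\to\bar a_{xv}$. In a limit strategy, $Z,S,R$ are mirrored by their partners, and there are elements $z_Z,z_S,z_R$ of the $L^2$ space of the algebra they generate such that:
\begin{itemize}
\item[(a)] $z_x=[z_x]_x$, $\ \|xz_xx^\perp\|_2\leq\bar n_x^+$ and $\|x^\perp z_xx\|_2\leq\bar n_x^-$;
\item[(b)] $\bar a_{xv}=\re\tau(z_xv-z_vx)$;
\item[(c)] with $\delta x=(z_x-z_x^*)/2$, we have $\sum_j\tau(x_1\cdots x_{j-1}(\delta x_j)x_{j+1}\cdots x_k)=0$ for all $x_1,\dots,x_k\in\{Z,S,R\}$.
\end{itemize}
The existence of such elements, for fixed $\bar n_x^\pm$ and $\bar a_{xv}$, passes to further limits of strategies.
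\end{lemma}

\begin{proof}
Put $\zeta_x=(x-x')\psi=xx'^\perp\psi-x^\perp x'\psi$, so that $\|\zeta_x\|=O(\eps)$. For polynomials $m$ in $Z,S,R$ define
\[ \tau(m^*z_x)=\lim\eps^{-1}\langle\zeta_x,m\psi\rangle. \]
The right side is bounded by a multiple of $\|m\|_2$, so $z_x$ exists. Since $mx\psi=x'm\psi+O(\eps)$, applying $x$ or $x'$ to $\zeta_x$ corresponds to multiplying $z_x$ by $x$ on the left or on the right. This gives (a). Item (b) follows from $a_{xv}=\langle\zeta_x,v'\psi\rangle-\langle x'\psi,\zeta_v\rangle$.

Because $x'$ commutes with $m$,
\[ \langle xm\rangle-\langle mx\rangle=\langle m\psi,\zeta_x\rangle-\langle\zeta_x,m^*\psi\rangle. \]
After division by $\eps$ this converges to $-2\tau((\delta x)m)$. Summing over the cyclic rotations of $x_1\cdots x_k$, the left sides cancel, and we obtain (c). Finally, (a)--(c) are closed conditions on the trace and on the functionals $m\mapsto\tau(m^*z_x)$, which proves the last assertion.
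\end{proof}

The next construction provides examples. Let $Z,S,R$ be projections in a tracial algebra $\cM$. Let $h$ and $d_x=[d_x]_x$ be selfadjoint elements of $\cM$. On $L^2(\cM)$ take $\psi=(1+\eps h)/\|1+\eps h\|_2$. Let Alice act on the left by projections $x+\eps d_x+O(\eps^2)$, and let Bob act on the right by $x$. Then $\zeta_x=\eps z_x+O(\eps^2)$, where
\begin{equation}\label{zmodel}
z_x=d_x+[x,h],\qquad \delta x=[x,h].
\end{equation}
These elements satisfy (a)--(c), with equality in (a).

\section{Proof of the theorem}\label{proof}

Take $w,\lambda,\mu$ from Proposition \ref{wordgap}. Choose a tracial algebra $\cN^\circ$ and a projection $P^\circ\in M_L(\cN^\circ)$ whose value in $\cP(Y_w,\lambda J_w-\mu)$ is smaller than the infimum over embeddable algebras. Put $\cM^\circ=M_{2L}\otimes\cN^\circ$, and regard $P^\circ$ as a subprojection of $S^\perp$ by means of \eqref{compress}.

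\subsection{The model strategies}

These depend on four small positive parameters $\kappa,\eta,s,\eps$. We mark their data with a circle.

Let $R^\kappa=U_\kappa R_wU_\kappa^*$. The vectors $U_\kappa i_k$ and $U_\kappa o_k$ are eigenvectors of $h_\kappa$. Add to $h_\kappa$ a real scalar on each space ${\rm span}\{i_k,o_k\}$, chosen successively so that $U_\kappa o_{k-1}$ and $U_\kappa i_k$ receive the same eigenvalue. The resulting operator $h$ commutes with $R^\kappa$, and $[x,h]=[x,h_\kappa]$ for $x\in\cB$.

Choose projections $R^\circ=R^\kappa-\eta[V'_\kappa]_{R^\kappa}+O(\eta^2)$, so that $[R^\circ,h]=-\eta[V_\kappa]_{R^\kappa}+O(\eta^2)$. Apply the construction \eqref{zmodel} to $Z,S,R^\circ$ and $h$, with
\[ d_S=[Z]_S,\qquad d_Z=-\kappa[S]_Z,\qquad d_R=\eta[S]_{R^\circ}. \]
Put $W_\kappa=S+V_\kappa$. Since $V_\kappa^*=-V_\kappa$, we obtain
\begin{equation}\label{zs}
z_S^\circ=2SZS^\perp,\qquad z_Z^\circ=-2\kappa Z^\perp SZ,\qquad z_R^\circ=\eta[W_\kappa^*]_{R^\kappa}+O(\eta^2).
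\end{equation}

It remains to define the fourth pair. Write $Z_0=Z-\frac12$. For a projection $P\leq S^\perp$, with $\bar P=S^\perp-P$, put
\[ \Xi(P)=PZ_0\bar P+\bar PZ_0P+2PZ_0S_-+2\bar PZ_0S_+. \]
We have $S^\perp Z_0S^\perp=-\frac y2\sigma S^\perp$ and $S^\perp Z_0S_\pm Z_0S^\perp=\frac14\nu^2c_\pm S^\perp$. Therefore
\begin{equation}\label{Xi}
\|\Xi(P)\|_2^2=2y^2\big(\tau(Pc_+)-\tau(Pc_+Pc_+)\big)+\nu^2\big(\tau(Pc_-)+\tau(\bar Pc_+)\big).
\end{equation}
Let $\Xi^\circ=\Xi(P^\circ)$ and $K=\Xi^\circ+(\Xi^\circ S)^*$. This element is selfadjoint and off-diagonal with respect to $S_++P^\circ$. Also $S^\perp K=\Xi^\circ$ and $SKS=0$. Alice's fourth projection is left multiplication by $P^\circ$. Bob's is right multiplication by a projection
\[ Q^\circ=S_++P^\circ+sK+O(s^2). \]

Assume now, for a contradiction, that $C_{qa}(4,2)=C_{qc}(4,2)$. For each choice of the parameters, take a finite dimensional tensor product strategy whose correlation is within $\eps^3$ of that of the model. We let $\eps,s,\eta,\kappa$ tend to $0$, in this order.

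\subsection{The limit $\eps\to0$}

We obtain an approximable strategy with the same correlation as the model has at $\eps=0$. In particular $\tau(S)=1/2$ and $PS'\psi=0$, and so $PS\psi=0$. It has elements $z_x$ as in Lemma \ref{first}, and the numbers $\bar n_x^\pm$ and $\bar a_{xv}$ are those given by \eqref{zs}. These numbers do not depend on $s$.

Let $n=\|SZS^\perp\|_2=\|Z^\perp SZ\|_2$. Then $n^2=\frac14\tau(S(1-\gamma^2))$, and in the model $n^\circ=\nu/\sqrt8$. By Lemma \ref{first} (a),
\[ z_S=Sz_SS^\perp,\quad \|z_S\|_2\leq2n^\circ,\qquad z_Z=Z^\perp z_ZZ,\quad \|z_Z\|_2\leq2\kappa n^\circ. \]
Hence by (b) and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
2(1+\kappa)(n^\circ)^2=\re\tau(z_SZ-z_ZS)\leq2(1+\kappa)n^\circ n.
\end{equation}
So $n\geq n^\circ$, which says that $\tau(S\gamma^2)\leq y^2/2$. Put $G=\langle SZ_0S\,Q\rangle$. Since $Q$ commutes with $SZ_0S$,
\begin{equation}\label{G}
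G\leq\langle(SZ_0S)_+\rangle=\tfrac14\tau(S\gamma)+\tfrac14\tau(S|\gamma|)\leq\tfrac14\tau(S\gamma)+\tfrac y8=:G_0.
\end{equation}
The number $\tau(S\gamma)$ is determined by the correlation, and computing it in the model gives $G_0=\frac y2\tau^\circ(S_+)$.

Next let $\xi=(S^\perp Q-P)\psi$ and $g=\langle Z_0Q\rangle-\langle P(Z'-\frac12)\rangle$. As $PS\psi=0$,
\[ \|\xi\|^2=\langle S^\perp Q\rangle+\langle P\rangle-2\langle PQ\rangle. \]
So both $\|\xi\|$ and $g$ are determined by the correlation. Splitting $Q\psi=SQ\psi+P\psi+\xi$ gives $g=\re\langle Q\psi,SZ_0\psi\rangle+\re\langle\xi,Z_0\psi\rangle$. Moreover
\[ \langle Q\psi,SZ_0S^\perp\psi\rangle=\langle Z_0S\psi,S^\perp Q\psi\rangle=\langle Z_0S\psi,\xi\rangle, \]
because $\langle Z_0S\psi,P\psi\rangle=\langle Z_0\psi,PS'\psi\rangle=0$. With $D=Z_0(1+S)$ we conclude that
\begin{equation}\label{gid}
g=G+\re\langle\xi,D\psi\rangle.
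\end{equation}
Now $D\psi=D'\psi$ for an operator $D'$ of Bob, so $\langle\xi,SD\psi\rangle=-\langle\psi,D'PS\psi\rangle=0$. Also $P\xi=-PQ^\perp\psi$ and $P^\perp\xi=QP^\perp S^\perp\psi$. So $\xi$ lies in the range of the projection $PQ^\perp+P^\perp Q$. It follows that
\begin{equation}\label{gineq}
g\leq G+\|\xi\|\,\chi,\qquad \chi=\|(PQ^\perp+P^\perp Q)S^\perp D\psi\|.
\end{equation}

The identity \eqref{gid} also holds in the model, where $\psi=1$. There $\xi=s\Xi^\circ+O(s^2)$ and $G=G_0+O(s^2)$. The element $\Xi^\circ$ is the orthogonal projection of $D$ onto a sum of corners of $\cM^\circ$, so $\langle\Xi^\circ,D\rangle=\|\Xi^\circ\|_2^2$. Therefore
\[ g=G_0+s\|\Xi^\circ\|_2^2+O(s^2),\qquad \|\xi\|=s\|\Xi^\circ\|_2+O(s^2). \]
These two values are shared by our approximable strategy. Comparing them with \eqref{G} and \eqref{gineq}, we find that
\begin{equation}\label{slim}
\xi\to0,\qquad G\to G_0,\qquad \liminf\chi\geq\|\Xi^\circ\|_2\qquad\text{as } s\to0.
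\end{equation}

\subsection{The limit $s\to0$}

The limit strategy is approximable, and it again has elements $z_x$. So \eqref{CS} and \eqref{G} hold for it, and by \eqref{slim} there is equality throughout \eqref{G}.

Equality in the last step of \eqref{G} forces $|\gamma|S=yS$. On the spectral projection of $|\gamma|$ at $y$, the projections $S$ and $S^\perp$ are equivalent. This spectral projection therefore has trace $1$, and $\gamma^2=y^2$. So $Z$ and $S$ generate a copy of $\cB$, with the same trace as in the model since $\tau(S\gamma)$ is the same. Now $n=n^\circ$, and equality in \eqref{CS} gives
\begin{equation}\label{zadv}
z_S=2SZS^\perp,\qquad z_Z=-2\kappa Z^\perp SZ.
\end{equation}

Equality in the first step of \eqref{G} gives $S_+Q^\perp\psi=S_-Q\psi=0$, that is, $SQ\psi=S_+\psi$. Together with $\xi=0$ this yields
\[ Q\psi=(S_++P)\psi,\qquad P\psi=S'^\perp QS'^\perp\psi. \]
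Thus $P$ is mirrored. By Lemma \ref{amen}, Alice's four projections generate an embeddable tracial algebra $\cM$, in which $P\leq S^\perp$. The operator $Q$ acts on $L^2(\cM)$ as right multiplication by $S_++P$. Hence $\chi=\|\Xi(P)\|_2$.

The correlation determines $\tau(RS_+)=\langle RQ\rangle-\langle PR'\rangle$. It also determines $\tau(Pc_+)$, since $\tau(PZ_0)=-\frac y2\tau(P\sigma)$. Using \eqref{Xi} and \eqref{slim}, we have proved:
\begin{itemize}
\item[(A)] $\tau(x)$ for $x\in\cB$, and $\tau(Rx)$ for $x\in\{1,Z,S,S_+\}$, have their model values;
\item[(B)] $\tau(P)$ and $\tau(PR)$ have their model values, and $\tau(Pc_+Pc_+)$ is at most its model value.
\end{itemize}

By \eqref{zadv}, $\delta Z=[Z,h_\kappa]$ and $\delta S=[S,h_\kappa]$. So the Leibniz rule in Lemma \ref{first} (c) gives, for $v_1,v_2\in\cB$,
\begin{align}
\tau(R[v_1,h_\kappa])&=-\tau((\delta R)v_1),\label{one}\\
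\tau(R[v_1,h_\kappa]Rv_2)+\tau(Rv_1R[v_2,h_\kappa])&=-\tau((\delta R)v_1Rv_2)-\tau(Rv_1(\delta R)v_2).\label{two}
\end{align}
Here $\|\delta R\|_2\leq\|z_R\|_2\leq\|z_R^\circ\|_2=O(\eta)$.

We also have $\re\tau(z_SR)=\tau(R[Z]_S)$, and $\tau((\delta R)V_\kappa)=\re\tau(z_RV_\kappa)$ because $V_\kappa^*=-V_\kappa$. So Lemma \ref{first} (b), Lemma \ref{split} and \eqref{one} combine to give
\[ \bar a_{RS}+\tau(RF_\kappa)=\re\tau(z_RW_\kappa). \]
The same identity holds in the model. By (A) the left side has its model value, which by \eqref{zs} is $\eta\|[W_\kappa]_{R^\kappa}\|_2^2+O(\eta^2)$. Since $z_R=[z_R]_R$, we obtain
\begin{equation}\label{gain}
\eta\|[W_\kappa]_{R^\kappa}\|_2^2+O(\eta^2)\leq\big(\eta\|[W_\kappa]_{R^\kappa}\|_2+O(\eta^2)\big)\,\|[W_\kappa]_R\|_2.
\end{equation}

\subsection{The limits $\eta\to0$ and $\kappa\to0$}

Take a tracial ultraproduct of the algebras $\cM$ as $\eta\to0$. It is embeddable. In it, (A) and (B) hold with $R^\kappa$ as the model projection, and \eqref{gain} becomes
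\[ \|[W_\kappa]_R\|_2\geq\|[W_\kappa]_{R^\kappa}\|_2. \]
The right sides of \eqref{one} and \eqref{two} tend to $0$. So $\tau(Rv_1)=0$ for every eigenvector $v_1$ of $x\mapsto[x,h_\kappa]$ with nonzero eigenvalue. Likewise $\tau(Rv_1Rv_2)=0$ for eigenvectors whose eigenvalues have nonzero sum.

Apply this to the eigenvectors \eqref{eig} and their adjoints. None of $\omega_\pm$, $\omega_++\omega_-$ and $\omega_+-\omega_-$ is zero. Hence the identities in Proposition \ref{rigid} (2) hold with $\Pi,u,u_\pm$ conjugated by $U_\kappa$.

Finally take an ultraproduct as $\kappa\to0$. We have $U_\kappa\to1$, $R^\kappa\to R_w$ and $W_\kappa\to(1+W)/2$. We arrive at an embeddable algebra which satisfies (B) and all the hypotheses of Proposition \ref{rigid}. It is therefore $M_{2L}\otimes\cN$, with $\cN$ embeddable and $R=R_w\otimes1$. By \eqref{compress} the projection $P\leq S^\perp$ is a projection in $M_L(\cN)$, and (B) reads
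\[ \tr P=\tr P^\circ,\qquad \tr(PJ_w)=\tr(P^\circ J_w),\qquad \tr(PY_wPY_w)\leq\tr(P^\circ Y_wP^\circ Y_w). \]
So the value of $P$ in $\cP(Y_w,\lambda J_w-\mu)$ is at most that of $P^\circ$. This contradicts the choice of $P^\circ$, and proves Theorem \ref{main}. \qed

\medskip

{\bf Remark.} The proof shows that one of the model correlations lies outside $C_{qa}(4,2)$. It does not give numerical values for the parameters, or for the size of the separation.

\section{Real and complex operator systems}\label{real}

\begin{corollary}
For $n\geq4$ and $m\geq2$ we have $C_{qa}(n,m)\neq C_{qc}(n,m)$. The same holds for the corresponding sets defined with real C$^*$-algebras.
\end{corollary}

\begin{proof}
Extend a separating correlation by measurements with a fixed outcome, and by outcomes which never occur. An approximation of the extension would give one of the original correlation, by discarding measurements and merging outcomes. The real and complex sets coincide by \cite[Section 13]{BR}.
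\end{proof}

The noncommutative cube ${\rm nc}(n)$ of \cite{FKPT} is the span of $1$ and the generators $g_1,\dots,g_n$ in the full C$^*$-algebra of the free product of $n$ copies of $\bZ_2$. Its real form ${\rm nc}_\bR(n)$ is studied in \cite[Section 11]{BR}. Kirchberg's conjecture is equivalent to the equality of certain minimal and commuting tensor products at all matrix levels, and its failure does not say at which level they differ. For the five dimensional cube we can now name the level.

\begin{corollary}
There is a real matrix $(t_{ij})_{i,j=0}^4$ such that, with $g_0=1$, the element $\sum_{i,j}t_{ij}\,g_i\otimes g_j$ is positive in ${\rm nc}_\bR(4)\otimes_{\min}{\rm nc}_\bR(4)$ but not in ${\rm nc}_\bR(4)\otimes_{\mathfrak c}{\rm nc}_\bR(4)$. The same element distinguishes the complex tensor products.
\end{corollary}

\begin{proof}
By \cite[Proposition 6.2]{Harris}, $C_{qa}(n,2)=C_{qc}(n,2)$ if and only if the minimal and commuting tensor squares of ${\rm nc}(n)$ have the same positive cone at the first level. So Theorem \ref{main} gives such an element in the complex case. Its coefficients are real because it is selfadjoint. The system ${\rm nc}(4)$ is the complexification of ${\rm nc}_\bR(4)$, and both tensor products commute with complexification \cite[Section 10]{BR}. Hence positivity of this element means the same in the real and in the complex tensor products.
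\end{proof}

{\bf Remark.} Our argument does not decide the scenarios $(3,2)$ and $(2,3)$. It uses three mutually noncommuting projections to generate the chain, and it needs a fourth even to distinguish the two letters. Nor does it determine the least number of questions for a synchronous binary counterexample, since the derivation in Lemma \ref{first} vanishes for synchronous strategies.

\end{document}
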